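\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_+}
\newcommand{\Hk}{\operatorname H}
\newcommand{\PP}{\operatorname P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Hankel Operators and Product $BMO$: A Counterexample]
{Bounded Hankel Operators in Several Complex Variables
with Symbols outside Product $BMO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hk_b$ be the little Hankel operator with analytic symbol $b$ on
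$H^2(\Cp^n)$. Ferguson and Lacey, for $n=2$, and Lacey and Terwilleger, for all
$n$, asserted that
\[
\norm{\Hk_b}\simeq\norm b_{BMO(\Cp^n)},
\]
with the product $BMO$ of Chang and Fefferman on the right. Their proofs are
known to have a gap. We show that it cannot be filled: the equivalence is false
for every $n\ge2$. So are the corresponding lower bound for iterated
commutators and the weak factorization of $H^1(\Cp^n)$. The counterexample is a
version of Carleson's quilt made of diagonal strips, and the estimates need
only Plancherel's theorem and counting on a binary tree.
\end{abstract}

\maketitle

\section{Introduction}

The main theorem of Lacey and Terwilleger \cite{LT} states that the norm of a
little Hankel operator in $n$ complex variables is comparable to the product
$BMO$ norm of its symbol. We do not give a simpler proof of that theorem,
because it is false as stated. We give a short, self-contained disproof for
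every $n\ge2$. What remains true is the upper bound for the operator, and the
full equivalence for $n=1$, which is Nehari's theorem \cite{Nehari} combined
with $H^1$--$BMO$ duality.

The argument of \cite{LT} extends the two variable argument of Ferguson and
Lacey \cite{FL}. Volberg found that an inequality on which both depend is
false; see Holmes, Treil and Volberg \cite[Section 10]{HTV}. That left the
statement itself undecided, and it is listed as open in \cite{LW}. The symbol
is known to lie in $BMO$ when the operator belongs to a Schatten class $S^p$,
$p<\infty$, by work of Bampouras and Perfekt \cite{BP} for $n=2$ and of Li and
Wang \cite{LW} in general. Ortega-Cerd\`a and Seip \cite{OS} showed that the
constant in Nehari's theorem on the polydisc must grow with $n$. We know of no
earlier counterexample in a fixed dimension.

Write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. For
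$p=1,2$, the space $H^p(\Cp^n)$ consists of the $f\in L^p(\R^n)$ whose Fourier
transform is supported in $[0,\infty)^n$, with the $L^p$ norm. Let
$\PP^\oplus$ and $\PP^\ominus$ be the orthogonal projections onto $H^2$ and
$\overline{H^2}$. The \emph{little Hankel operator} with symbol $b$ is
$\Hk_bf=\PP^\ominus(\overline bf)$, $f\in H^2$. Thus
\begin{equation}\label{e.form}
\norm{\Hk_b}=\sup\Bigl\{\Bigl|\int_{\R^n}\overline b\,fg\,dx\Bigr| :
f,g\in H^2\cap L^\infty,\ \norm f_2=\norm g_2=1\Bigr\}.
\end{equation}
As in \cite{LT}, $BMO(\Cp^n)$ is the dual of $H^1(\Cp^n)$. Chang and Fefferman
\cite{CF} characterized this space by a Carleson condition over open sets. The
only property that we use is the duality inequality
\begin{equation}\label{e.dual}
\abs{\langle h,b\rangle}\lesssim\norm h_1\norm b_{BMO(\Cp^n)},
\qquad h\in H^1\cap H^2,\quad b\in H^2 .
\end{equation}

\begin{theorem}\label{t.main}
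Let $n\ge2$. For each integer $d\ge1$ there is a Schwartz function
$b_d\in H^2(\Cp^n)$ such that
\[
\norm{\Hk_{b_d}}\lesssim1,\qquad \norm{b_d}_2\simeq1,\qquad
\norm{b_d}_1\lesssim d^{-1/2},
\]
and hence $\norm{b_d}_{BMO(\Cp^n)}\gtrsim\sqrt d$. Moreover, there is a
$b\in H^2(\Cp^n)$ for which $\Hk_b$ is bounded and $b\notin BMO(\Cp^n)$.
\end{theorem}

The two reformulations discussed in \cite{LT} fail as well. Let $\mathcal H_j$
be the Hilbert transform in $x_j$, let $\operatorname M_b$ be multiplication
by $b$, and put
\[
C_b=[\cdots[[\operatorname M_b,\mathcal H_1],\mathcal H_2],\dots,\mathcal H_n].
\]
Let $H^2\widehat\odot H^2$ be the Banach space of sums $\sum f_kg_k$ with
$f_k,g_k\in H^2$ and $\sum\norm{f_k}_2\norm{g_k}_2<\infty$, normed by the
infimum of the last quantity.

\begin{corollary}\label{c.main}
Let $n\ge2$. There is no constant $K$ with
$\norm b_{BMO}\le K\norm{C_b}_{2\to2}$ for all Schwartz functions $b$. The
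space $H^2(\Cp^n)\widehat\odot H^2(\Cp^n)$ is a proper subspace of
$H^1(\Cp^n)$.
\end{corollary}

The construction joins two known ideas. The first is Carleson's quilt
\cite{Carleson}, in the recursive form described by Tao \cite{Tao}. It produces
many sets of total measure one whose union is small, and this makes the $BMO$
norm large. The tree and the quadratic recursion below are adapted from it. The
second is that a real function may have its spectrum in the two quadrants
$\xi_1\xi_2<0$, where $\PP^\oplus$ and $\PP^\ominus$ do not see it. This is the
source of the gap described in \cite{HTV}. Abakumov, Domelevo, Petermichl and
Poltoratski \cite{ADPP} showed that it happens for the indicator of a diagonal
strip.

We build a quilt in which every cut is made along diagonal strips. The new
point is Lemma~\ref{l.embed}: such a quilt satisfies a Carleson embedding
inequality for \emph{analytic} functions, with a constant independent of the
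size of its union. That inequality is enough to bound the Hankel operator.

Constants implied by $\lesssim$ and $\simeq$ depend at most on $n$, and never
on $d$. For $E\subset\R^2$, we write $\PP_E$ for the Fourier projection onto
$E$. Functions on $\T^2=\R^2/\Z^2$ are also regarded as periodic functions on
$\R^2$.

\section{The Upper Bound, and a Reduction}

The valid half of the equivalence follows at once from \eqref{e.form} and
\eqref{e.dual}. Since $fg\in H^1$ and $\norm{fg}_1\le\norm f_2\norm g_2$, we
have $\norm{\Hk_b}\lesssim\norm b_{BMO}$. The failure of the other half comes
down to the following statement in two variables.

\begin{proposition}\label{p.B}
For each $d\ge1$ there is a trigonometric polynomial $B$ on $\T^2$, with all
frequencies in $\{1,2,\dots\}^2$, such that
\begin{gather}
\label{e.norms}
\tfrac12\le\norm B_{L^2(\T^2)}^2\le1,\qquad
\norm B_{L^1(\T^2)}\le 2d^{-1/2},\\
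\label{e.hankel}
\Bigl|\int_{\R^2}\overline B\,fg\,dx\Bigr|\le40\,\norm f_2\norm g_2,
\qquad f,g\in H^2(\Cp^2).
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Fix a Schwartz function $\psi$ on $\R^n$ with $\norm\psi_2=1$ and
$\widehat\psi$ supported in $[0,\frac12]^n$. Set
\[
b_d(x)=B(x_1,x_2)\,e(x_3+\dots+x_n)\,\overline{\psi(x)},
\]
omitting the middle factor if $n=2$. The spectrum of $b_d$ lies in disjoint
cubes $\lambda-[0,\frac12]^n$ with $\lambda\in\{1,2,\dots\}^n$. So
$b_d\in H^2$ and $\norm{b_d}_2=\norm B_{L^2(\T^2)}$. Also,
\[
\norm{b_d}_1\le\norm B_{L^1(\T^2)}\,\sup_x\sum_{k\in\Z^n}\abs{\psi(x+k)}
\lesssim d^{-1/2}.
\]
If $f,g\in H^2(\Cp^n)$, then $\psi f\in H^2(\Cp^n)$. For almost every
$(x_3,\dots,x_n)$, the slices of $\psi f$ and $g$ belong to $H^2(\Cp^2)$.
Applying \eqref{e.hankel} to these slices, and then Cauchy--Schwarz, gives
$\norm{\Hk_{b_d}}\le40\norm\psi_\infty$. Taking $h=b=b_d$ in \eqref{e.dual}
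gives $\norm{b_d}_{BMO}\gtrsim\sqrt d$.

For the last assertion, let $X$ be the space of $b\in H^2$ with
$\norm b_X:=\norm b_2+\norm{\Hk_b}<\infty$. It is complete, because the
supremum in \eqref{e.form} is lower semicontinuous on $L^2$. The functionals
$\Lambda_d(b)=\langle b,b_d\rangle/\norm{b_d}_1$ are continuous on $X$, and
testing on $b_d$ shows that $\norm{\Lambda_d}\gtrsim\sqrt d$. By the uniform
boundedness principle, some $b\in X$ has $\sup_d\abs{\Lambda_d(b)}=\infty$.
By \eqref{e.dual}, this $b$ is not in $BMO$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
For $\sigma\in\{\pm1\}^n$, let $\PP^\sigma$ be the Fourier projection onto the
corresponding orthant. On its range, $\mathcal H_j$ is the scalar $-i\sigma_j$.
Hence
\[
\PP^\tau C_b\PP^\sigma=\prod_{j=1}^n i(\tau_j-\sigma_j)\cdot
\PP^\tau\operatorname M_b\PP^\sigma ,
\]
which vanishes unless $\tau=-\sigma$. Multiplication by $b_d$ cannot lower any
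coordinate of a frequency, so only the block from $\overline{H^2}$ to $H^2$
remains. That is, $C_{b_d}=(2i)^n\PP^\oplus\operatorname M_{b_d}\PP^\ominus$,
and $\norm{C_{b_d}}_{2\to2}=2^n\norm{\Hk_{b_d}}\lesssim1$. This proves the
first claim.

If $b_d=\sum f_kg_k$, then
$\norm{b_d}_2^2\le\norm{\Hk_{b_d}}\sum\norm{f_k}_2\norm{g_k}_2$. Thus $b_d$ has
norm $\gtrsim1$ in $H^2\widehat\odot H^2$, while its $H^1$ norm tends to zero.
By the open mapping theorem, the continuous inclusion of
$H^2\widehat\odot H^2$ in $H^1$ is not onto.
\end{proof}

The rest of the paper proves Proposition~\ref{p.B}, with $d$ fixed.

\section{The Tree, the Frequencies and the Symbol}

Let $\mathcal T$ be the tree of words in the letters $0,1$ of length at most
$d$, including the empty word. Let $\mathcal L$ be its set of $2^d$ leaves, the
words of length $d$. Write $u\preceq v$ if $u$ is an initial segment of $v$,
and $u\prec v$ if in addition $u\ne v$. In the latter case $u$ is an
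\emph{ancestor} of $v$. Each leaf has $d$ ancestors.

Let $\chi$ be the $1$-periodic indicator of $[0,\frac12)$. By taking a Fej\'er
mean of $\chi$, we obtain a trigonometric polynomial $\phi$, of some degree
$D\ge1$, with
\[
0\le\phi\le1,\qquad\int_0^1\phi=\tfrac12,\qquad
\int_0^1\abs{\phi-\chi}\le\epsilon:=d^{-2}2^{-d-2}.
\]
Put $\mu=\int_0^1\phi^2$. Since $\phi^2\le\phi$ and
$\abs{\phi^2-\chi}\le2\abs{\phi-\chi}$,
\begin{equation}\label{e.mu}
\tfrac12-2\epsilon\le\mu\le\tfrac12 .
\end{equation}

List $\mathcal T$ in dictionary order twice, first with $0$ before $1$, and
then with $1$ before $0$. In both lists a word precedes its extensions. Let
$p(v),q(v)\in\{1,2,\dots\}$ be the positions of $v$ in the two lists, and set
\[
N=32D,\qquad\alpha_v=N^{p(v)},\qquad\beta_v=N^{q(v)}.
\]
We need two properties of these numbers.
\begin{itemize}
\item[(T1)] $u\prec v$ if and only if $\alpha_u<\alpha_v$ and
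$\beta_u<\beta_v$.
\item[(T2)] If $u\prec v$ and $\alpha_u\le\alpha_w\le\alpha_v$, then
$u\preceq w$. The same holds with $\beta$ in place of $\alpha$.
\end{itemize}
The first holds because two words, neither of which extends the other, appear
in opposite orders in the two lists. The second holds because a word and its
extensions occupy consecutive positions in each list.

For $v\in\mathcal T$ and $\ell\in\mathcal L$, define
\[
\theta_v(x)=\alpha_vx_1-\beta_vx_2,\qquad
\Phi_\ell=\prod_{v\prec\ell}\phi(\theta_v),\qquad
e_\ell(x)=e(\alpha_\ell x_1+\beta_\ell x_2).
\]
Note the minus sign in $\theta_v$ and the plus sign in $e_\ell$. The symbol is
\begin{equation}\label{e.B}
B=\sum_{\ell\in\mathcal L}e_\ell\,\Phi_\ell .
\end{equation}

When one leaf $\ell$ is under discussion, we let
$v_0\prec v_1\prec\dots\prec v_d=\ell$ be its path from the root, and
abbreviate $\alpha_{v_k},\beta_{v_k},\theta_{v_k}$ to
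$\alpha_k,\beta_k,\theta_k$. Multiplying out $\Phi_\ell$ or $\Phi_\ell^2$ gives
a linear combination of exponentials $e(\zeta\cdot x)$ with
\begin{equation}\label{e.zeta}
\zeta=\sum_{r=0}^{d-1}m_r\,(\alpha_r,-\beta_r),\qquad
m_r\in\Z,\quad\abs{m_r}\le2D.
\end{equation}

\begin{lemma}\label{l.freq}
Let $\zeta$ be as in \eqref{e.zeta}, and let $0\le k\le d$.
\begin{itemize}
\item[(a)] If $m_r=0$ for all $r\ge k$, then $\abs{\zeta_1}\le\alpha_k/8$ and
$\abs{\zeta_2}\le\beta_k/8$.
\item[(b)] If $m_r\ne0$ for some $r\ge k$, then $\abs{\zeta_1}\ge\alpha_k/2$,
$\abs{\zeta_2}\ge\beta_k/2$, and $\zeta_1,\zeta_2$ have opposite signs.
\end{itemize}
\end{lemma}

\begin{proof}
The $\alpha_r$ are increasing powers of $N$, so
$2D\sum_{r<k}\alpha_r\le2D\alpha_k/(N-1)\le\alpha_k/8$, and likewise for
$\beta$. This is (a). For (b), take the last $r$ with $m_r\ne0$ and apply (a)
to the sum of the earlier terms.
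\end{proof}

By (a) with $k=d$, the frequencies of $e_\ell\Phi_\ell$ lie in
\begin{equation}\label{e.spec}
[\tfrac78\alpha_\ell,\tfrac98\alpha_\ell]\times
[\tfrac78\beta_\ell,\tfrac98\beta_\ell].
\end{equation}
These rectangles are pairwise disjoint and lie in the open positive quadrant.

\section{The $BMO$ Lower Bound}

We prove \eqref{e.norms}. All integrals in this section are over $\T^2$.

The summands in \eqref{e.B} are orthogonal by \eqref{e.spec}. By
Lemma~\ref{l.freq}(b), $\zeta=0$ only when every $m_r$ vanishes, so
$\int\Phi_\ell^2=\mu^d$. Therefore $\int\abs B^2=(2\mu)^d$. By \eqref{e.mu},
this is at most $1$ and at least $1-4d\epsilon\ge\frac12$.

For the $L^1$ norm, call $v$ \emph{open} at $x$ if $\chi(\theta_v(x))=1$. These
events are independent, each with probability $\frac12$. Indeed, let
$\mathcal S\subset\mathcal T$ be nonempty, and let $u\in\mathcal S$ have the
smallest $\alpha_u$. Translating $x_1$ by $1/(2\alpha_u)$ changes $\theta_u$ by
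$\frac12$. Since $N$ is even, it changes $\theta_v$ by an integer for every
other $v\in\mathcal S$. So $\prod_{v\in\mathcal S}(2\chi(\theta_v)-1)$ changes
sign, and has mean zero. This says that the functions $2\chi(\theta_v)-1$ are
independent symmetric signs.

Let $U$ be the set of $x$ at which some leaf has all its ancestors open. We
estimate $\abs U$ by the classical computation for a critical branching
process. Let $\rho_k$ be the probability of the corresponding event for a tree
of depth $k$, so that $\abs U=\rho_d$. For the event to occur, the root must be
open and at least one of its two subtrees must succeed. Hence
\[
\rho_0=1,\qquad
\rho_{k+1}=\tfrac12\bigl(1-(1-\rho_k)^2\bigr)=\rho_k(1-\tfrac12\rho_k).
\]
It follows that $1/\rho_{k+1}\ge1/\rho_k+\frac12$, and so $\abs U\le2/d$.

Off $U$, we have $\prod_{v\prec\ell}\chi(\theta_v)=0$ for every leaf, whence
$\Phi_\ell\le\sum_{v\prec\ell}\abs{\phi(\theta_v)-\chi(\theta_v)}$. Each term
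of this sum has integral at most $\epsilon$. Using Cauchy--Schwarz on $U$,
\[
\int\abs B\le\abs U^{1/2}+2^dd\,\epsilon\le\sqrt{2/d}+\frac1{4d}\le2d^{-1/2}.
\]

\section{The Bound for the Hankel Operator}\label{s.hankel}

We prove \eqref{e.hankel}. From here on, norms are those of $L^2(\R^2)$. For
$v\in\mathcal T$ and $\ell\in\mathcal L$, set
\[
Q_v=[0,\tfrac14\alpha_v)\times[0,\tfrac14\beta_v),\qquad
S_\ell=\bigl([0,2\alpha_\ell)\times[0,2\beta_\ell)\bigr)\setminus Q_\ell .
\]
The main estimate is the following, which is proved in the next section.

\begin{lemma}\label{l.embed}
For $f\in H^2(\Cp^2)$,
\[
\sum_{\ell\in\mathcal L}\norm{\Phi_\ell\,\PP_{Q_\ell}f}_2^2
\le13^2\,\norm f_2^2 .
\]
\end{lemma}

A point of $S_\ell$ has $\xi_1\in[\frac14\alpha_\ell,2\alpha_\ell)$ or
$\xi_2\in[\frac14\beta_\ell,2\beta_\ell)$. Each alternative holds for at most
one leaf, so
\begin{equation}\label{e.overlap}
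\sum_{\ell\in\mathcal L}\norm{\PP_{S_\ell}f}_2^2\le2\norm f_2^2 .
\end{equation}

Let $f,g\in H^2(\Cp^2)$, and let $\lambda$ be a frequency of $e_\ell\Phi_\ell$.
Then
\[
\int e(-\lambda\cdot x)\,fg\,dx=\int\widehat f(\xi)\,\widehat g(\lambda-\xi)\,d\xi .
\]
Only those $\xi$ for which $\xi$ and $\lambda-\xi$ are both in $[0,\infty)^2$
contribute. By \eqref{e.spec}, both points then lie in $Q_\ell\cup S_\ell$, and
they do not both lie in $Q_\ell$. Therefore
\[
\int\overline{e_\ell}\,\Phi_\ell\,fg
=\int\overline{e_\ell}\,\Phi_\ell\,
\bigl(\PP_{Q_\ell}f\cdot\PP_{S_\ell}g+\PP_{S_\ell}f\cdot\PP_{Q_\ell}g
+\PP_{S_\ell}f\cdot\PP_{S_\ell}g\bigr).
\]
As $0\le\Phi_\ell\le1$, the modulus of this expression is at most
\[
\norm{\Phi_\ell\PP_{Q_\ell}f}_2\norm{\PP_{S_\ell}g}_2
+\norm{\PP_{S_\ell}f}_2\norm{\Phi_\ell\PP_{Q_\ell}g}_2
+\norm{\PP_{S_\ell}f}_2\norm{\PP_{S_\ell}g}_2 .
\]
Sum over $\ell$, and use Cauchy--Schwarz, Lemma~\ref{l.embed} and
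\eqref{e.overlap}. The result is at most $(26\sqrt2+2)\norm f_2\norm g_2$,
which gives \eqref{e.hankel}.

\section{The Embedding Lemma}\label{s.embed}

We first estimate the term of a single leaf by a weighted integral of
$\abs{\widehat f}^2$, and then sum the weights over the leaves.

\subsection*{The Estimate for One Leaf}

Fix $\ell$, with path $v_0\prec\dots\prec v_d$, and put
$\alpha_{-1}=\beta_{-1}=0$. Partition $Q_\ell$ into the rectangles
\[
R_{ij}=[\tfrac14\alpha_{i-1},\tfrac14\alpha_i)\times
[\tfrac14\beta_{j-1},\tfrac14\beta_j),\qquad0\le i,j\le d,
\]
and set
\[
f_{ij}=\PP_{R_{ij}}f,\qquad F_k=\sum_{\max(i,j)=k}f_{ij}.
\]
Then $\PP_{Q_\ell}f=\sum_{k=0}^dF_k$. The spectrum of $F_k$ lies in $Q_{v_k}$,
and outside $Q_{v_{k-1}}$ if $k\ge1$.

We claim that
\begin{equation}\label{e.orth}
\int\Phi_\ell^2\,F_k\overline{F_{k'}}\,dx=0,\qquad k'\ge k+2 .
\end{equation}
This is the step in which analyticity and the minus sign in $\theta_v$ work
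together. Expand $\Phi_\ell^2$ as in \eqref{e.zeta}. A term $e(\zeta\cdot x)$
can contribute only if $\eta+\zeta\in Q_{v_{k'}}\setminus Q_{v_{k'-1}}$ for
some $\eta\in Q_{v_k}$. In case (b) of Lemma~\ref{l.freq}, either
$\zeta_1\le-\alpha_k/2$ or $\zeta_2\le-\beta_k/2$. Then $\eta+\zeta$ has a
negative coordinate, so it is not in $Q_{v_{k'}}$. In case (a), the coordinates
of $\eta+\zeta$ are less than $\frac38\alpha_k$ and $\frac38\beta_k$. If they
are nonnegative, then $\eta+\zeta\in Q_{v_{k+1}}\subset Q_{v_{k'-1}}$. So no
term contributes, and \eqref{e.orth} holds. Separating even and odd $k$, we get
\begin{equation}\label{e.step1}
\norm{\Phi_\ell\PP_{Q_\ell}f}_2^2\le2\sum_{k=0}^d\norm{\Phi_\ell F_k}_2^2 .
\end{equation}

Next, we claim that
\begin{equation}\label{e.step2}
\norm{\Phi_\ell f_{ij}}_2^2\le2^{\min(i,j)-d}\,\norm{f_{ij}}_2^2 .
\end{equation}
Put $s=\min(i,j)$. Since $0\le\phi\le1$, we have
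$\Phi_\ell^2\le\prod_{s\le r<d}\phi(\theta_r)^2$. Multiply out this product.
The term with all $m_r=0$ is the constant $\mu^{d-s}\le2^{s-d}$. By
Lemma~\ref{l.freq}(b), every other term has $\abs{\zeta_1}\ge\alpha_s/2$ and
$\abs{\zeta_2}\ge\beta_s/2$. But $R_{ij}$ has width at most $\alpha_s/4$ if
$s=i$, and height at most $\beta_s/4$ if $s=j$. So $R_{ij}+\zeta$ is disjoint
from $R_{ij}$, and these other terms integrate to zero against
$\abs{f_{ij}}^2$. This proves \eqref{e.step2}.

For each $k$ we have $\sum_{\max(i,j)=k}2^{-\abs{i-j}/2}<6$. By
Cauchy--Schwarz and \eqref{e.step2},
\[
\norm{\Phi_\ell F_k}_2^2
\le6\sum_{\max(i,j)=k}2^{\abs{i-j}/2}\norm{\Phi_\ell f_{ij}}_2^2
\le6\sum_{\max(i,j)=k}2^{(i+j)/2-d}\norm{f_{ij}}_2^2 .
\]
For $\xi\in Q_\ell$, let $i_\ell(\xi),j_\ell(\xi)$ be the indices of the
rectangle $R_{ij}$ containing $\xi$. With \eqref{e.step1} and Plancherel's
theorem, we arrive at
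\begin{equation}\label{e.leaf}
\norm{\Phi_\ell\PP_{Q_\ell}f}_2^2\le12\int_{Q_\ell}
2^{(i_\ell(\xi)+j_\ell(\xi))/2-d}\,\abs{\widehat f(\xi)}^2\,d\xi .
\end{equation}

\subsection*{The Sum over the Leaves}

Since $12\cdot14<13^2$, Lemma~\ref{l.embed} follows from \eqref{e.leaf} once we
show that
\begin{equation}\label{e.count}
\sum_{\ell\,:\,\xi\in Q_\ell}2^{(i_\ell(\xi)+j_\ell(\xi))/2-d}\le14,
\qquad\xi\in[0,\infty)^2 .
\end{equation}
Fix $\xi$, and let
\[
\mathcal A_1=\{v\in\mathcal T:\alpha_v\le4\xi_1\},\qquad
\mathcal A_2=\{v\in\mathcal T:\beta_v\le4\xi_2\}.
\]
The leaves in \eqref{e.count} are those outside
$\mathcal A_1\cup\mathcal A_2$, and we consider only these. The ancestors of
such a leaf that lie in $\mathcal A_1$ are its first $i_\ell$ ancestors, and
those in $\mathcal A_2$ are its first $j_\ell$.

By (T1), every member of $\mathcal A_1\cap\mathcal A_2$ is an ancestor of
$\ell$. Hence
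\[
\min(i_\ell,j_\ell)=s:=\#(\mathcal A_1\cap\mathcal A_2),
\]
and this number does not depend on $\ell$.

Suppose that $i_\ell=k\ge1$, and let $w$ be the member of $\mathcal A_1$ with
the largest $\alpha_w$. Then $\alpha_{v_{k-1}}\le\alpha_w<\alpha_\ell$, so
$v_{k-1}\preceq w$ by (T2). Thus the first $k-1$ letters of $\ell$ are those of
$w$, and at most $2^{d-k+1}$ leaves have $i_\ell=k$. This bound is trivial for
$k=0$, and it holds equally for $j_\ell$. So at most $2^{d-k+2}$ leaves have
$\max(i_\ell,j_\ell)=k$, and the sum in \eqref{e.count} is at most
\[
\sum_{k\ge s}2^{d-k+2}\,2^{(k+s)/2-d}=\frac4{1-2^{-1/2}}<14 .
\]
This proves Lemma~\ref{l.embed}, and with it Proposition~\ref{p.B},
Theorem~\ref{t.main} and Corollary~\ref{c.main}. \qed

\subsection*{Two Remarks on the Bidisc}

Sections~\ref{s.hankel} and~\ref{s.embed} apply without change to
$f,g\in H^2(\mathbb D^2)$, with sums over $\Z^2$ replacing integrals in $\xi$.
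So the analytic polynomial $B$ defines a Hankel form of norm at most $40$ on
the bidisc. Any bounded function on $\T^2$ that defines the same form has
supremum norm at least
$\norm B_{L^2(\T^2)}^2/\norm B_{L^1(\T^2)}\ge\sqrt d/4$. Thus Nehari's theorem
fails on the bidisc too.

The example also shows where the earlier argument breaks. Section 5 of
\cite{LT} infers $\norm{\PP^\ominus\abs a^2}_2\ge2^{-n}\norm a_4^2$, for an
analytic function $a$, from the symmetry of the Fourier transform of
$\abs a^2$. That symmetry relates only opposite orthants. For $a=B$ on $\T^2$,
every nonzero frequency of $\abs B^2$ has $\xi_1\xi_2<0$. This follows from
Lemma~\ref{l.freq}(b) for the diagonal terms, and from (T1) and \eqref{e.spec}
for the cross terms. The projection of $\abs B^2$ onto the closed negative
quadrant is therefore a constant of size at most $1$. On the other hand,
H\"older's inequality gives
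$\norm B_{L^4(\T^2)}^2\ge\norm B_{L^2(\T^2)}^3/\norm B_{L^1(\T^2)}\gtrsim\sqrt d$.

\end{document}
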